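\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\HT}{A^{\mathrm{HT}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title[Alternating sign matrices and percolation]{Alternating sign matrices and the critical exponents of bond percolation on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for critical bond percolation on a cylinder, the probability of a natural event with $2k$ alternating arms is a number of alternating sign trapezoids divided by the square of a number of half-turn symmetric alternating sign matrices. We also prove the conjecture of Mitra and Nienhuis on the number of loops that surround a point on a cylinder of even circumference. It follows that the one-arm probability and the alternating $2k$-arm probabilities on $\mathbb{Z}^2$ are within constant factors of $n^{-5/48}$ and $n^{-(4k^2-1)/12}$. In particular, the power laws with the exponents $\beta=5/36$, $\gamma=43/18$, $\nu=4/3$, $\eta=5/24$ and $\delta=91/5$ hold on the square lattice up to constant factors.
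\end{abstract}

\maketitle

\section{Introduction}

An {\it alternating sign matrix} is a square array of $0$s, $1$s and $-1$s in which the non-zero entries of each row and each column read $1,-1,1,\ldots,-1,1$. An example is
$$
\left(\begin{array}{rrrr} 0&1&0&0\\ 1&-1&1&0\\ 0&1&-1&1\\ 0&0&1&0 \end{array}\right),
$$
which is moreover invariant under a half-turn. By theorems of Zeilberger \cite{zeilberger} and Kuperberg \cite{kuperberg}, the numbers of all such matrices of order $n$ and of the half-turn symmetric ones of order $2n$ are
\begin{equation}
\label{asm}
A_n=\prod_{j=0}^{n-1}\frac{(3j+1)!}{(n+j)!}
\qquad\text{and}\qquad
\HT_{2n}=A_n^2\prod_{j=0}^{n-1}\frac{3j+2}{3j+1}.
\end{equation}
A third family with a product formula is given by the determinants of Andrews \cite{andrews},
$$
D_m(K)=\det_{0\le i,j\le m-1}\left(\delta_{i,j}+\binom{K+i+j}{i}\right).
$$
We have $D_{n-1}(2)=A_n$, and in general $D_m(K)$ counts the $(m,K+1)$-alternating sign trapezoids, see \cite{trapezoids}.

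\medskip

Stroganov \cite{stroganov} and Fischer \cite{fischer} found linear relations between the enumerations of alternating sign matrices that are refined by boundary rows and columns. Fischer pointed to the symmetry in the spectral parameters as a likely source of these relations. In this article we apply that kind of symmetry to the refinement by link patterns, which is the one that connects alternating sign matrices with percolation. We obtain exact formulas for arm probabilities in terms of the three families above, and they determine the critical exponents of the square lattice.

\subsection{Some known results on alternating sign matrices and percolation}
In each unit square of $\mathbb{Z}^2$, choose one of the two diagonals independently with probability $1/2$. The chosen diagonals between points with even coordinate sum are the {\it open} edges of critical bond percolation on a rotated square lattice. The other chosen diagonals are the {\it dual-open} edges. In each square we also draw the two quarter circles that join midpoints of adjacent sides and avoid the chosen diagonal. They combine to {\it loops}, which separate the clusters from the dual clusters. This is the dense $O(1)$ loop model. Throughout, $L$ is even, and $\PP_L$ and $\EE_L$ refer to the model on the cylinder $(\mathbb{R}/L\mathbb{Z})\times\mathbb{R}$.

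\medskip

The curves in a half-cylinder match $L$ points of its boundary. Razumov and Stroganov \cite{rs} conjectured that the law of this matching is a refined enumeration of alternating sign matrices, and Cantini and Sportiello \cite{cs1,cs2} proved this. Di Francesco and Zinn-Justin \cite{dfzj} introduced spectral parameters, which turn the probabilities into polynomials that satisfy recursions. The version of these polynomials that we need appears in \cite{dfzjz,kp}. Pairings of two such polynomial vectors were used by Cantini \cite{cantini} for the XXZ chain, and by Ikhlef and Ponsaing \cite{ip}, who obtained the boundary exponent $1/3$ of percolation.

\medskip

The exponents in the bulk were predicted by Coulomb gas methods \cite{nienhuis,sd}. For site percolation on the triangular lattice they were derived from conformal invariance by Lawler, Schramm and Werner \cite{lsw} and by Smirnov and Werner \cite{sw}; see \cite{dglz} for sharp asymptotics on that lattice. On the square lattice, rotational invariance \cite{dkkmo} and the convergence of the six-vertex height function \cite{dklm} offer an approach through scaling limits. Such arguments typically give estimates with an error factor $n^{o(1)}$, and we claim no priority for estimates of that form. Our subject is exact formulas and bounds up to constants, and we use no scaling limit.

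\subsection{Arms and loops on a cylinder -- the exact formulas}
Let $1\le k<L$. The loops meet the {\it slit} $[0,k]\times\{0\}$ in $k$ points. Cutting them at these points produces $k$ {\it strands}, each with both ends on the slit. If the slit is shrunk to a point, every strand becomes a simple closed curve. Let $\mathcal{A}_k$ be the event that none of these curves is contractible. It forces $2k$ interfaces to run from the slit to a distance of order $L$.

\begin{theo}
\label{arms}
For even $L$ and $1\le k<L$, we have
$$
\PP_L(\mathcal{A}_k)=\frac{D_{L-k}(2k)}{(\HT_L)^2}.
$$
\end{theo}

For instance, $\PP_4(\mathcal{A}_1)=42/100$ and $\PP_4(\mathcal{A}_2)=9/100$. The case $k=1$ says that the loop through a given point winds around the cylinder with probability $A_L/(\HT_L)^2$. This was conjectured by Mitra and Nienhuis \cite{mn1}. We have not seen the cases $k\ge2$ stated before. The next formula is the main conjecture of \cite{mn1,mn2} for even circumference.

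\begin{theo}
\label{nest}
Let $N$ be the number of contractible loops that surround the origin. For even $L$ and $w=b^2+b^{-2}$, we have
$$
\EE_L\left(w^N\right)=\frac{1}{(\HT_L)^2}\det_{0\le i,j\le L-1}\left(b\,\delta_{i,j}+b^{-1}\binom{i+j}{i}\right).
$$
\end{theo}

For $L=4$ this is $(70+29w+w^2)/100$.

\subsection{The critical exponents of the square lattice -- the main theorem}
We return to the plane. Let $\Lambda_n=\{(x,y):|x|+|y|\le n\}$, which is a box of the rotated lattice. Let $\pi_1(n)$ be the probability that an open path joins the origin to $\partial\Lambda_n$. Let $\pi_{2k}(n)$ be the probability that the annulus $\Lambda_n\setminus\Lambda_r$ is crossed by $2k$ disjoint paths that are alternately open and dual-open. Here $r=r(k)$ is any fixed, sufficiently large radius. We write $f\asymp g$ if $f/g$ stays between two positive constants.

\begin{theo}
\label{main}
For critical bond percolation on the square lattice and every fixed $k\ge1$, we have, as $n\to\infty$,
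$$
\pi_1(n)\asymp n^{-5/48}\qquad\text{and}\qquad \pi_{2k}(n)\asymp n^{-(4k^2-1)/12}.
$$
\end{theo}

Now let the edges be open with probability $p$, and let $C$ be the cluster of the origin. Denote by $\theta(p)$ the probability that $C$ is infinite, by $\chi(p)$ the expectation of $|C|\,1_{|C|<\infty}$, and by $\xi(p)$ the correlation length. Kesten's scaling relations turn Theorem~\ref{main} into the following.

\begin{cor}
\label{exponents}
As $p\to1/2$, with $p>1/2$ in the statement on $\theta$, we have
$$
\xi(p)\asymp|p-\tfrac12|^{-4/3},\qquad \theta(p)\asymp(p-\tfrac12)^{5/36},\qquad \chi(p)\asymp|p-\tfrac12|^{-43/18}.
$$
At $p=1/2$ we have $\PP(v\in C)\asymp|v|^{-5/24}$ for vertices $v\ne0$, and $\PP(|C|\ge n)\asymp n^{-5/91}$.
\end{cor}

The idea behind Theorem~\ref{arms} is to give the two sides of the slit independent spectral parameters, and to allow them different numbers of sites. A specialization then moves a site from one side to the other, and the resulting recursion can be solved. Section~\ref{prel} collects the preliminaries, and Section~\ref{warmup} computes the normalization as a warm-up. Theorems~\ref{arms} and~\ref{nest} are proved in Sections~\ref{secarms} and~\ref{secnest}. Their asymptotics are derived in Section~\ref{asymptotics} and transferred to the plane in Section~\ref{plane}.

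\section{Preliminaries: the vector $\Psi_L$ and the sum $\Phi_m$}
\label{prel}

We set $\lambda=\pi/3$ and $[u]=\sin u/\sin\lambda$, and we constantly use
\begin{equation}
\label{trig}
[\lambda]=[2\lambda]=1,\qquad [2\lambda-u]=[\lambda+u]=[\lambda-u]+[u].
\end{equation}
A function {\it has degree $d$} in $x$ if it is a linear combination of the $e^{\ii\mu x}$ with $\mu\in\{-d,-d+2,\ldots,d\}$. Such a function is zero if it vanishes at $d+1$ points that are distinct modulo $\pi$. We also set
$$
V(x_1,\ldots,x_k)=\prod_{1\le i<j\le k}[\lambda+x_i-x_j].
$$

\subsection{Link patterns and the transfer matrix}
The {\it sites} of the lower half-cylinder are the points $(j-\frac12,0)$, labelled by $j$ modulo $L$. A {\it link pattern} is an isotopy class of $L/2$ disjoint arcs in the half-cylinder that match the sites. Each arc cuts off a disc. We denote the arc by $(i,j)$, with $i<j<i+L$, if this disc borders the boundary interval from $i$ to $j$. Thus $(i,j)$ and $(i+L,j+L)$ are the same arc. An arc $(i,i+1)$ is {\it short}. The {\it nest} $\nu_L$ consists of the arcs $(L+1-j,L+j)$, $1\le j\le L/2$.

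\medskip

We work with formal linear combinations of link patterns. The operator $\cup_i$ inserts two new sites $i,i+1$ joined by a short arc. The operator $\cap_i$ joins the sites $i,i+1$ and removes them. Closed loops are always erased, whether they are contractible or not. We put $e_i=\cup_i\cap_i$, and $\rho$ is the rotation that moves site $j$ to $j+1$. The operators
$$
R_i(u)=\frac{[\lambda-u]+[u]\,e_i}{[\lambda+u]}
$$
preserve the sum of the components of a vector. They satisfy $R_i(u)R_i(-u)=1$ and
\begin{align}
R_i(v)R_{i+1}(u+v)R_i(u)&=R_{i+1}(u)R_i(u+v)R_{i+1}(v), \label{ybe}\\
R_{i+1}(u-\lambda)R_i(u)\,\cup_{i+1}&=\cup_i. \label{slide}
\end{align}
These standard identities of diagrams follow by expanding and using \eqref{trig}.

\medskip

The transfer matrix $T_L(x)$, where $x=(x_1,\ldots,x_L)$, adds a row of squares on top of a link pattern. Put $u_j=\lambda/2-x_j$. In the $j$-th square, the quarter circles that join left to top and bottom to right have weight $[\lambda-u_j]/[\lambda+u_j]$, and the other choice has weight $[u_j]/[\lambda+u_j]$. The two weights add up to $1$, and both equal $1/2$ if $x_j=0$. Read from south-west to north-east, the square is the diagram $R(u_j)$. Let $s_i$ interchange $x_i$ and $x_{i+1}$. Then \eqref{ybe} and \eqref{slide} give
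\begin{align}
R_i(x_i-x_{i+1})\,T_L(x)&=T_L(s_ix)\,R_i(x_i-x_{i+1}), \label{RT}\\
T_L(x)\,\cup_i&=\cup_i\,T_{L-2}(y)\qquad\text{if } x_{i+1}=x_i+\lambda, \label{Tcup}
\end{align}
where $y$ is the list of the variables other than $x_i$ and $x_{i+1}$.

\subsection{The properties of $\Psi_L$}
The next lemma is essentially contained in \cite{dfzjz,kp}. Everything depends on the degree bound, so we give a full proof.

\begin{lem}
\label{psi}
For even $L\ge0$ there are vectors $\Psi_L(x)=\sum_\sigma\Psi_\sigma(x)\,\sigma$, with $\Psi_0=1$, that have the following properties.
\begin{enumerate}
\item[(a)] $\Psi_L(s_ix)=R_i(x_i-x_{i+1})\Psi_L(x)$ and $\Psi_L(x_L,x_1,\ldots,x_{L-1})=\rho\,\Psi_L(x)$.
\item[(b)] $\Psi_{\nu_L}(x)=V(x)$.
\item[(c)] Each $\Psi_\sigma$ is a linear combination of functions $e^{\ii(\mu_1x_1+\cdots+\mu_Lx_L)}$, where the $\mu_j$ are odd integers and $|\sum_{j\in J}\mu_j|\le|J|(L-|J|)$ for every $J\subseteq\{1,\ldots,L\}$. In particular, $\Psi_L$ has degree $L-1$ in each variable.
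\item[(d)] Suppose that two cyclically consecutive variables are $t$ and $t+\lambda$, in this order, and let $y$ be the list of the others. Then $\Psi_L$ is obtained from $\prod_j[\lambda+y_j-t]^2\,\Psi_{L-2}(y)$ by inserting a short arc at these two sites.
\item[(e)] Let $Z_L=\sum_\sigma\Psi_\sigma$. Under $\PP_L$, the lower half-cylinder has link pattern $\sigma$ with probability $\Psi_\sigma(0)/Z_L(0)$.
\end{enumerate}
\end{lem}

{\it Proof.} A row in which the two kinds of squares alternate produces a link pattern that does not depend on what lies below it. Hence all loops are almost surely finite, the Markov chain $T_L(0)$ has a unique stationary vector, and this vector is the law of the link pattern. As the columns of $T_L(x)$ sum to $1$, there is a unique vector $P(x)$ with $T_L(x)P(x)=P(x)$ and sum of components $1$. It is rational in the $e^{\ii x_j}$ and regular at $0$. By uniqueness, \eqref{RT} and rotational invariance, $P$ satisfies (a), with $i$ read modulo $L$. The first relation in (a) can be written as
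\begin{equation}
\label{divided}
e_iP=d_iP,\qquad d_if=f+[\lambda+u]\,\frac{s_if-f}{[u]},\qquad u=x_i-x_{i+1}.
\end{equation}

We claim that every component of $P$ arises from $P_{\nu_L}$ by permuting variables, applying operators $d_i$ and taking linear combinations. Let $|\sigma|$ be the sum of $j-i$ over the arcs $(i,j)$ of $\sigma$. We say that $\sigma$ has a {\it valley} at $i$ if it contains two different arcs $(j,i)$ and $(i+1,k)$. In this case $e_i$ replaces them by $(j,k)$ and $(i,i+1)$, so that $|e_i\sigma|=|\sigma|+2$. Moreover, $\sigma$ can be recovered from $e_i\sigma$, because $(j,k)$ is the arc immediately enclosing $(i,i+1)$. If there is no valley at $i$, then $i$ and $i+1$ belong to the same arc or to two nested arcs, and $|e_i\sigma|\le|\sigma|$. So if $\sigma$ has a valley at $i$, the component $e_i\sigma$ of \eqref{divided} expresses $P_\sigma$ in terms of components $P_\tau$ with $|\tau|>|\sigma|$. A link pattern without valleys is a rotation of $\nu_L$. The claim follows by descending induction on $|\sigma|$. In particular, $P_{\nu_L}\ne0$.

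For $1\le i<L$ the nest has no short arc $(i,i+1)$. Therefore $s_i$ multiplies $P_{\nu_L}$ by $[\lambda-u]/[\lambda+u]$. It does the same to $V$, so $V/P_{\nu_L}$ is symmetric. Hence $\Psi_L=(V/P_{\nu_L})P$ satisfies (a) and (b), and the claim holds for it as well. The function $V$ satisfies (c). The conditions on $\mu$ in (c) are invariant under permutations, and the inequalities are convex. The operator $d_i$ maps the exponential with exponent vector $\mu$ to a combination of exponentials whose exponent vectors have odd entries and lie on the segment from $\mu$ to $s_i\mu$. This proves (c). Property (e) follows since $\Psi_L(0)$ is a non-zero multiple of $P(0)$.

For (d) we may assume that $x_1=t$ and $x_2=t+\lambda$. Multiplying (a) by $[\lambda+u]$ and setting $u=-\lambda$ gives $\Psi_L=e_1\Psi_L$. So $\Psi_L=\cup_1X$ for some vector $X$. By \eqref{Tcup}, $X$ is fixed by $T_{L-2}(y)$, and hence it is a multiple of $\Psi_{L-2}(y)$. The factor can be read off from the rotated nest whose short arc is $(1,2)$. It equals
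$$
\frac{V(t+\lambda,y,t)}{V(y)}=[2\lambda]\prod_j[2\lambda+t-y_j][\lambda+y_j-t]=\prod_j[\lambda+y_j-t]^2. \qed
$$

\subsection{A sum over signs and its homogeneous limit}
For $\zeta=(\zeta_1,\ldots,\zeta_K)$ and $z=(z_1,\ldots,z_m)$ we define
\begin{equation}
\label{phi}
\Phi_m(\zeta;z)=\sum_{\epsilon\in\{1,-1\}^m}\ \prod_{i=1}^m\Big(b^{\epsilon_i}\prod_{a=1}^K[\lambda+\epsilon_i(\zeta_a-z_i)]\Big)\prod_{i<j}g_{ij},
\end{equation}
where, with $s=\epsilon_i(z_j-z_i)$,
$$
g_{ij}=[\lambda+s][\lambda-s]\quad\text{if }\epsilon_i=\epsilon_j,\qquad\qquad g_{ij}=\frac{[\lambda+s]^3}{[s]}\quad\text{if }\epsilon_i\ne\epsilon_j.
$$
Note that $g_{ij}=g_{ji}$. Thus $\Phi_m$ is symmetric in $z$ as well as in $\zeta$, and it has degree $m$ in each $\zeta_a$.

\begin{lem}
\label{limit}
We have
$$
\lim_{z\to0}\Phi_m(0,\ldots,0;z)=\det_{0\le i,j\le m-1}\left(b\,\delta_{i,j}+b^{-1}\binom{K+i+j}{i}\right).
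$$
\end{lem}

{\it Proof.} We use Cauchy's determinant
$$
\det\frac1{[x_i-y_j]}=\frac{\prod_{i<j}[x_i-x_j][y_j-y_i]}{\prod_{i,j}[x_i-y_j]}
$$
with $x_i=z_i+\epsilon_i\lambda$ and $y_j=z_j$. It shows that $\det\big(1/[\lambda+\epsilon_i(z_i-z_j)]\big)$ is a product over the pairs $i<j$. The factor of a pair is $-[s]^2/([\lambda+s][\lambda-s])$ if $\epsilon_i=\epsilon_j$, and $-[s][\lambda+s]/[\lambda-s]^2$ otherwise. In both cases it becomes $g_{ij}$ when multiplied by $-[\lambda+s]^2[\lambda-s]^2/[s]^2$. By linearity in the rows, we obtain
\begin{multline}
\label{cauchy}
\Phi_m(0,\ldots,0;z)=\prod_{i<j}\frac{[\lambda+z_i-z_j]^2[\lambda-z_i+z_j]^2}{-[z_j-z_i]^2}\\
\times\det_{1\le i,j\le m}\left(\frac{b\,[\lambda-z_i]^K}{[\lambda+z_i-z_j]}+\frac{b^{-1}[\lambda+z_i]^K}{[\lambda-z_i+z_j]}\right).
\end{multline}
Now we change variables, in the manner of \cite{bdz}. Let $u_i=[z_i]/[\lambda+z_i]$ and $v_j=-[z_j]/[\lambda-z_j]$. From \eqref{trig} and $[\lambda+x][\lambda-y]+[x][y]=[\lambda+x-y]$ we see that the entry of the determinant is
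$$
\frac{[\lambda-z_i]^K}{[\lambda+z_i][\lambda-z_j]}\,f(u_i,v_j),\qquad\text{where}\quad f(u,v)=\frac{b}{1-uv}+\frac{b^{-1}(1-u)^{-K}}{1-u-v}.
$$
As $z\to0$, the prefactor tends to $1$, and so does $(u_j-u_i)(v_j-v_i)/(-[z_j-z_i]^2)$. For any $f$ that is analytic at the origin, $\det f(u_i,v_j)/\prod_{i<j}(u_j-u_i)(v_j-v_i)$ tends to the determinant of the coefficients of $u^iv^j$ in $f$, where $0\le i,j\le m-1$. These coefficients are the entries in the statement. \qed

\section{A warm-up: the sum of the components}
\label{warmup}

The following sum rule is due to Di Francesco, Zinn-Justin and Zuber \cite{dfzjz}. Its derivation shows our method in the simplest case.

\begin{prop}
\label{norm}
We have $Z_L(0)=\HT_L$.
\end{prop}

{\it Proof.} By Lemma~\ref{psi}, $Z_L$ is symmetric, has degree $L-1$ in each variable, and satisfies
\begin{equation}
\label{Zrec}
Z_L(t,t+\lambda,y)=\prod_j[\lambda+y_j-t]^2\,Z_{L-2}(y).
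\end{equation}
This prescribes $2(L-1)\ge L$ values in the first variable, so these properties determine $Z_L$. Let $L=2n$, $Y_n=(n-1,n-1,\ldots,1,1,0,0)$ and $Y'_n=(n,n-1,n-1,\ldots,1,1,0)$. We claim that
\begin{equation}
\label{schur}
Z_L(x)=3^{-n(n-1)}e^{-\ii(L-1)(x_1+\cdots+x_L)}\,s_{Y_n}(X)\,s_{Y'_n}(X),
\end{equation}
where $X_j=e^{2\ii x_j}$ and $s_Y$ is the Schur function. The right-hand side is symmetric and has the correct degree.

Let $q=e^{2\ii\lambda}$. In the bialternant formula for either Schur function, the exponents avoid one residue class modulo $3$. So both functions vanish if three of the variables are $c,qc,q^2c$. Hence $s_{Y_n}(c,qc,X')$ and $s_{Y'_n}(c,qc,X')$ are divisible by $\prod_j(X'_j-q^2c)$. As polynomials in $c$ they have degree at most $L-2$ and $L-1$, respectively. Their lowest terms are $s_{Y_{n-1}}(X')\prod_jX'_j$ and $(1+q)c\,s_{Y'_{n-1}}(X')\prod_jX'_j$. Their product is therefore
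$$
(1+q)c\,\prod_j(X'_j-q^2c)^2\;s_{Y_{n-1}}(X')\,s_{Y'_{n-1}}(X').
$$
For $c=e^{2\ii t}$ and $X'_j=e^{2\ii y_j}$ we have $(1+q)c=e^{\ii(2t+\lambda)}$ and
$$
(X'_j-q^2c)^2=3e^{\ii(2y_j+2t+\lambda)}[\lambda+y_j-t]^2.
$$
This gives \eqref{Zrec} for the right-hand side of \eqref{schur}, and the claim follows. Finally, $3^{-n(n-1)}s_{Y_n}(1,\ldots,1)\,s_{Y'_n}(1,\ldots,1)=\HT_{2n}$ by Okada \cite{okada}. \qed

\section{Proof of Theorem~\ref{arms}}
\label{secarms}

In this section we set $b=1$ in \eqref{phi}.

\subsection{Gluing two half-cylinders around a hole}
Let $k,l,m\ge0$ be such that $k+m$ and $l+m$ are even and $K=k+l>0$. Take a link pattern $\sigma$ on $k+m$ sites in the lower half-cylinder, and the mirror image of a link pattern $\tau$ on $l+m$ sites in the upper half-cylinder. Glue the halves along a boundary interval that contains the last $m$ sites of each. The result is a cylinder with a hole, and the remaining $K$ sites lie on the boundary of the hole. We set $I_{k,l}(\sigma,\tau)=0$ if some strand ending on the hole becomes contractible when the hole is shrunk to a point, and $I_{k,l}(\sigma,\tau)=1$ otherwise. Closed loops play no role. We extend $I_{k,l}$ bilinearly and define
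$$
G_{k,l}(\xi;\eta;z)=I_{k,l}\big(\Psi_{k+m}(\xi,z),\,\Psi_{l+m}(-\eta,-z)\big),
$$
where $\xi$, $\eta$ and $z$ are lists of $k$, $l$ and $m$ variables.

\begin{prop}
\label{key}
We have $G_{k,l}(\xi;\eta;z)=V(\xi)\,V(-\eta)\,\Phi_m(\xi,\eta;z)$.
\end{prop}

This implies Theorem~\ref{arms}. Indeed, the two halves of the cylinder are independent, and the mirror image of the upper half has the same law as the lower half. So for $l=k$ and $m=L-k$ we have $G_{k,k}(0;0;0)=Z_L(0)^2\,\PP_L(\mathcal{A}_k)$. As $V(0)=1$, it remains to apply Lemma~\ref{limit} and Proposition~\ref{norm}.

\medskip

In order to prove the proposition, we put $S_{k,l}=G_{k,l}/(V(\xi)V(-\eta))$.

\subsection{Symmetry and degree}
For $1\le j<m$ we have $I_{k,l}(e_{k+j}\sigma,\tau)=I_{k,l}(\sigma,e_{l+j}\tau)$, since both sides describe the same picture. Interchanging $z_j$ and $z_{j+1}$ applies $R(u)$ to the lower vector and $R(-u)$ to the upper one, where $u=z_j-z_{j+1}$. These cancel, so $S_{k,l}$ is symmetric in $z$.

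For $1\le i<k$ we have $I_{k,l}(e_i\sigma,\tau)=0$, because the short arc $(i,i+1)$ is a contractible strand. So interchanging $\xi_i$ and $\xi_{i+1}$ multiplies $G_{k,l}$ and $V(\xi)$ by the same factor, and $S_{k,l}$ is symmetric in $\xi$. In the same way it is symmetric in $\eta$. If $S_{k,l}$ had a pole along $\xi_j-\xi_i=\lambda$ with $i<j$, then by symmetry it would have one along $\xi_i-\xi_j=\lambda$, where $V(\xi)$ does not vanish identically. The same applies to $\eta$. Hence $S_{k,l}$ has no poles, and by Lemma~\ref{psi}(c) it has degree $(k+m-1)-(k-1)=m$ in each $\xi_i$.

\subsection{Moving a site to the other side of the hole}
Let $k,m\ge1$, and suppose first that $\xi_k=z_1-\lambda$. Write $\xi'$ and $z'$ for the lists without $\xi_k$ and $z_1$. By Lemma~\ref{psi}(d), the lower link pattern has a short arc from the last site of the hole to the first glued site. If we enlarge the hole so that it absorbs this arc, then the upper site carrying $z_1$ becomes a site of the hole. Since $[\lambda+y-\xi_k]=[\lambda+z_1-y]$, we obtain
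$$
G_{k,l}(\xi;\eta;z)=\prod_{i<k}[\lambda+z_1-\xi_i]^2\prod_{j>1}[\lambda+z_1-z_j]^2\;G_{k-1,l+1}(\xi';\eta,z_1;z').
$$
Here $V(\xi)=V(\xi')\prod_{i<k}[\lambda+z_1-\xi_i]$ and $V(-\eta,-z_1)=V(-\eta)\prod_j[\lambda+z_1-\eta_j]$.

Suppose next that $\xi_1=z_m+\lambda$, and now write $\xi'$ and $z'$ for the lists without $\xi_1$ and $z_m$. The short arc is at the other end of the hole. After rotating the upper vector by Lemma~\ref{psi}(a), we obtain
$$
G_{k,l}(\xi;\eta;z)=\prod_{i>1}[\lambda+\xi_i-z_m]^2\prod_{j<m}[\lambda+z_j-z_m]^2\;G_{k-1,l+1}(\xi';z_m,\eta;z').
$$
Here $V(\xi)=V(\xi')\prod_{i>1}[\lambda+\xi_i-z_m]$ and $V(-z_m,-\eta)=V(-\eta)\prod_j[\lambda+\eta_j-z_m]$.

By the symmetries of $S_{k,l}$, the two cases combine as follows. For $\varepsilon=\pm1$ and $1\le r\le m$,
\begin{multline}
\label{Srec}
S_{k,l}(z_r+\varepsilon\lambda,\xi';\eta;z)\\
=\prod_{y\in(\xi',\eta)}[\lambda+\varepsilon(y-z_r)]\prod_{j\ne r}[\lambda+\varepsilon(z_j-z_r)]^2\;S_{k-1,l+1}(\xi';z_r,\eta;z'),
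\end{multline}
where $z'$ is the list $z$ without $z_r$.

\subsection{Solving the recursion}
We check that $\Phi_m$ satisfies \eqref{Srec}. Put $\zeta_1=z_r+\varepsilon\lambda$ in \eqref{phi}. The factor $[\lambda+\epsilon_r(\zeta_1-z_r)]$ is $1$ if $\epsilon_r=\varepsilon$ and $0$ otherwise, so only the terms with $\epsilon_r=\varepsilon$ remain. The factors that involve $z_r$ and the other $\zeta_a$ give the first product in \eqref{Srec}. For $j\ne r$ and $s=\varepsilon(z_j-z_r)$, we have
$$
[\lambda+\epsilon_j(\zeta_1-z_j)]\,g_{rj}=
\begin{cases}
[2\lambda-s]\,[\lambda+s][\lambda-s]&\text{if }\epsilon_j=\varepsilon,\\
[s]\,[\lambda+s]^3/[s]&\text{if }\epsilon_j=-\varepsilon.
\end{cases}
$$
In both cases this equals $[\lambda+s]^2\,[\lambda+\epsilon_j(z_r-z_j)]$. The squares give the second product in \eqref{Srec}, and what remains is $\Phi_{m-1}(z_r,\zeta_2,\ldots,\zeta_K;z')$.

\medskip

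Now we prove $S_{k,l}=\Phi_m$ by induction on $m$. If $m=0$, then $I_{k,l}(\sigma,\tau)=1$ precisely when every arc of $\sigma$ and of $\tau$ passes over the glued interval. This means that $\sigma=\nu_k$ and $\tau=\nu_l$, so $S_{k,l}=1=\Phi_0$ by Lemma~\ref{psi}(b).

Let $m\ge1$. We may assume that $k\ge1$. Otherwise we exchange the two halves and negate all variables, which does not change $\Phi_m$. For generic $z$, both $S_{k,l}$ and $\Phi_m$ have degree $m$ in $\xi_1$. By \eqref{Srec} and the induction hypothesis, they agree at the $2m\ge m+1$ points $z_r\pm\lambda$. So they are equal. This proves Proposition~\ref{key} and Theorem~\ref{arms}. \qed

\section{Proof of Theorem~\ref{nest}}
\label{secnest}

Here $K=0$, and we write $\Phi_L(z)$ for the sum \eqref{phi}. Glue a link pattern $\sigma$ to the mirror image of $\tau$ along the whole boundary. Let $\langle\sigma,\tau\rangle=w^N$, where $N$ counts the contractible loops around the origin, which lies between the sites $L$ and $1$. We extend this bilinearly and define
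$$
F_L(z)=\langle\Psi_L(z),\Psi_L(-z)\rangle.
$$
Then $F_L(0)=Z_L(0)^2\,\EE_L(w^N)$. By Lemma~\ref{limit} and Proposition~\ref{norm}, it suffices to show that $F_L=\Phi_L$. This is clear for $L=0$. For $L=2$ and $u=z_1-z_2$, we have
$$
F_2=(w+1)[\lambda+u][\lambda-u]+[\lambda+u]^2+[\lambda-u]^2,
$$
which equals $\Phi_2$ because $[u]=[\lambda+u]-[\lambda-u]$. We continue by induction on $L$.

\subsection{The recursion determines $F_L$ up to one constant}
As in Section~\ref{secarms}, $F_L$ is symmetric. It has degree $2(L-1)$ in each variable. Since $\cap_1R_1(u)=\cap_1$, the vector $\cap_1\Psi_L$ is symmetric in its first two variables. Therefore
$$
\cap_1\Psi_L(-t,-t-\lambda,-y)=\cap_1\Psi_L(-t-\lambda,-t,-y)=\prod_j[\lambda+y_j-t]^2\,\Psi_{L-2}(-y).
$$
Together with Lemma~\ref{psi}(d) and $\langle\cup_1\sigma,\tau\rangle=\langle\sigma,\cap_1\tau\rangle$, this gives
\begin{equation}
\label{Frec}
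F_L(t,t+\lambda,y)=\prod_j[\lambda+y_j-t]^4\,F_{L-2}(y).
\end{equation}

The function $\Phi_L$ is symmetric and $\pi$-periodic in each variable, and it has at most simple poles along $z_i=z_j$. A symmetric function cannot have a simple pole there. So $\Phi_L$ has no poles, and its growth shows that it has degree $2(L-1)$ in each variable. It also satisfies \eqref{Frec}. Indeed, if $z_1=t$ and $z_2=t+\lambda$, then $g_{12}=1$ for $(\epsilon_1,\epsilon_2)=(1,-1)$ and $g_{12}=0$ for the other signs. In the former case, $g_{1j}g_{2j}=[\lambda+z_j-t]^4$ for both values of $\epsilon_j$.

By the induction hypothesis, $F_L-\Phi_L$ vanishes whenever $z_j=z_i+\lambda$. Comparing degrees, we conclude that
\begin{equation}
\label{const}
F_L(z)-\Phi_L(z)=c_L\prod_{i\ne j}[\lambda+z_i-z_j]
\end{equation}
for a number $c_L$ that does not depend on $z$.

\subsection{Sending two variables to infinity}
Let $\omega=e^{\ii\lambda}$. As $e^{\ii u}\to\infty$, the operator $R_i(u)$ tends to $B_i=\omega+\omega^{-1}e_i$, and as $e^{\ii u}\to0$, it tends to $B_i^{-1}=\omega^{-1}+\omega e_i$. This is Kauffman's rule \cite{kauffman} for resolving a crossing, which we use as follows.

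Suppose that two systems of disjoint curves are drawn on an oriented surface, one {\it over} the other. Resolve each crossing in both ways, with weight $\omega$ if the over-curve turns left and with weight $\omega^{-1}$ if it turns right. Contractible loops have weight $1$. Thus $B_i$ is the crossing in which the over-curve moves from site $i$ up to site $i+1$. Since $B_iB_i^{-1}=1$, the result does not change if one system is moved by an isotopy that fixes the boundary. Exchanging the two systems interchanges $\omega$ and $\omega^{-1}$, and so does a reflection of the surface.

For link patterns $\sigma$ on the sites $1,2$ and $\tau$ on the sites $3,\ldots,M+2$ of the same half-cylinder, let $\sigma*_+\tau$ be the result of drawing $\sigma$ over $\tau$. Let $\sigma*_-\tau$ be the result of drawing $\tau$ over $\sigma$. Non-contractible loops are erased, as before. This is consistent, since a non-contractible loop of one system can be pushed towards the end of the half-cylinder, away from the other system.

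\begin{lem}
\label{infinity}
Let $M$ be even and $\Pi=\prod_{a=1}^2\prod_{j=1}^M[\xi_a+t-y_j]$. As $e^{\pm\ii t}\to\infty$,
$$
\Pi^{-1}\,\Psi_{M+2}(\xi_1+t,\xi_2+t,y)\longrightarrow\Psi_2(\xi_1,\xi_2)*_\pm\Psi_M(y).
$$
\end{lem}

{\it Proof.} We treat the upper sign; the other case is the same with $\omega^{-1}$ in place of $\omega$. The case $M=0$ is trivial, and we use induction on $M$. By Lemma~\ref{psi}(c), the exponents in $\Psi_{M+2}$ satisfy $\mu_1+\mu_2\le2M$. So the limit exists, and only the terms with $\mu_1+\mu_2=2M$ contribute to it. For these terms and $j\ge3$, Lemma~\ref{psi}(c) with $J=\{j\}$ and $J=\{1,2,j\}$ gives $-M-1\le\mu_j\le M-3$. Division by $\Pi$ adds $2$ to $\mu_j$, so the limit has degree $M-1$ in each $y_j$.

Let $X(y)$ be the difference of the limit and $\Psi_2*_+\Psi_M$. It has degree $M-1$ in each $y_j$, and for $1\le j<M$ it satisfies
\begin{equation}
\label{X}
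X(s_jy)=R_{j+2}(y_j-y_{j+1})X(y),\qquad B_1B_2\,X(y_M,y_1,\ldots,y_{M-1})=\rho\,X(y).
\end{equation}
For the limit, both relations follow from Lemma~\ref{psi}(a). For $\Psi_2*_+\Psi_M$, the first one is inherited from $\Psi_M$. In the second one, both sides are $\Psi_2$ on the sites $2,3$ drawn over $\Psi_M(y_M,y_1,\ldots,y_{M-1})$ on the other sites.

Next, $X$ vanishes if $y_2=y_1+\lambda$. This follows from Lemma~\ref{psi}(d) and the induction hypothesis, because
$$
\prod_{a=1}^2\frac{[\lambda+\xi_a+t-y_1]^2}{[\xi_a+t-y_1][\xi_a+t-y_1-\lambda]}\longrightarrow\omega^6=1.
$$
By the second relation in \eqref{X}, $X$ also vanishes if $y_1=y_M+\lambda$. For generic $y_2,\ldots,y_M$, the first relation allows us to permute these variables. So $X$ vanishes at the $2(M-1)\ge M$ points $y_1=y_j\pm\lambda$, and hence $X=0$. \qed

\subsection{The constant is zero}
Let $L\ge4$, $M=L-2$ and $z=(\xi_1+t,\xi_2+t,y)$. We divide \eqref{const} by $\Pi^2$ and let $e^{\ii t}\to\infty$. Lemma~\ref{infinity} applies with the upper sign to $\Psi_L(z)$ and with the lower sign to $\Psi_L(-z)$. The latter vector is reflected before it is glued. So in the limit of $F_L/\Pi^2$, the loops of $F_2(\xi)$ are drawn over the loops of $F_M(y)$ in both halves of the cylinder.

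The cylinder without the origin is a sphere with three punctures. Every simple closed curve on it is contractible or can be pushed towards one of the punctures. Hence the two systems of loops can be made disjoint, and $F_L/\Pi^2\to F_2(\xi)F_M(y)$.

In $\Phi_L$, each of the $2M$ factors $g_{ij}$ with $i\le2<j$ satisfies $g_{ij}/[z_i-z_j]^2\to-1$, whatever the signs are. Hence $\Phi_L/\Pi^2\to\Phi_2(\xi)\Phi_M(y)$. The two limits agree by the induction hypothesis, while the product in \eqref{const}, divided by $\Pi^2$, has a non-zero limit. So $c_L=0$, and Theorem~\ref{nest} is proved. \qed

\section{The asymptotics of the two determinants}
\label{asymptotics}

In this section $C$ denotes positive constants that do not depend on $L$ and may change from one formula to the next. The exponents in the second statement below were conjectured in \cite{mn2}, see also \cite{mitra}.

\begin{prop}
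\label{asy}
For fixed $k\ge1$ and $0\le\vartheta<\pi$, we have, as $L\to\infty$,
$$
\PP_L(\mathcal{A}_k)\sim C\,L^{-(4k^2-1)/12}\qquad\text{and}\qquad \EE_L\big((2\cos\vartheta)^N\big)\sim C\,L^{\frac1{12}-\frac{3\vartheta^2}{4\pi^2}}.
$$
In particular, $\vartheta=\pi/2$ gives $\PP_L(N=0)\sim C\,L^{-5/48}$.
\end{prop}

\subsection{Using the product formula}
Andrews' evaluation \cite{andrews}, in the form of \cite{mrr}, is $D_m(K)=\prod_{r=0}^{m-1}\Delta_r(K)$. Here $\Delta_0=2$ and, for $j\ge1$,
$$
\Delta_{2j}(K)=\frac{(K+2j+2)_j\,(\frac K2+2j+\frac32)_{j-1}}{(j)_j\,(\frac K2+j+\frac32)_{j-1}},\quad
\Delta_{2j-1}(K)=\frac{(K+2j)_{j-1}\,(\frac K2+2j+\frac12)_{j}}{(j)_j\,(\frac K2+j+\frac12)_{j-1}},
$$
with $(x)_j=x(x+1)\cdots(x+j-1)$. For $r=2j$ and $r=2j+1$, the quotient $\Delta_{r-1}(K+2)/\Delta_r(K)$ is
$$
\frac{K+6j+1}{2(K+3j+1)}\qquad\text{and}\qquad\frac{4(2j+1)(K+3j+2)(K+3j+3)}{(K+2j+2)(K+6j+3)(K+6j+5)},
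$$
respectively. Both expressions are $1-\frac{K+1}{3r}+O(r^{-2})$. Therefore we have $D_{m-1}(K+2)/D_m(K)\sim C\,m^{-(K+1)/3}$, and so
\begin{equation}
\label{ratio}
D_{L-k}(2k)\sim C\,L^{-k^2/3}\,D_L(0).
\end{equation}
By Stirling's formula, $A_{n+1}/A_n=(27/16)^{n+1/2}\big(1-\frac5{36n}+O(n^{-2})\big)$, so that $A_n\sim C\,(27/16)^{n^2/2}n^{-5/36}$. With \eqref{asm} this gives $A_L/(\HT_L)^2\sim C\,L^{-1/4}$. Since $A_L=D_{L-1}(2)$, the case $k=1$ of \eqref{ratio} shows that
$$
\EE_L\left(2^N\right)=\frac{D_L(0)}{(\HT_L)^2}\sim C\,L^{1/12}.
$$
This is the case $\vartheta=0$ of Proposition~\ref{asy}. Combined with \eqref{ratio} and Theorem~\ref{arms}, it also gives the statement on $\mathcal{A}_k$.

\subsection{Hankel determinants come in}
We fix $0<\vartheta<\pi$. Let $H_L[f]$ be the determinant of the moments $\int_{\mathbb{R}}x^{i+j}f(x)\,dx$, $0\le i,j\le L-1$. For $0\le\beta<1$ we put
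$$
W_\beta(x)=\frac{2}{\cosh2\pi x+\cos\pi\beta},\qquad \varphi(x)=\frac{\cosh(\pi x+\ii\vartheta/2)}{\cosh\pi x},\qquad Q_L(\beta)=\frac{H_L[W_\beta\,\varphi]}{H_L[W_\beta]}.
$$
We have $\int_{\mathbb{R}}e^{6ux}/\cosh(3\pi x)\,dx=1/(3\cos u)$ and $\cosh3\pi x=(2\cosh2\pi x-1)\cosh\pi x$. So for $b=e^{-\ii\vartheta/2}$ and small $s$,
$$
\frac{b}{[\lambda+s]}+\frac{b^{-1}}{[\lambda-s]}=\frac{3\sqrt3}{4}\int_{\mathbb{R}}e^{6sx}\,W_{2/3}(x)\,\varphi(x)\,dx.
$$
Letting $z\to0$ in \eqref{cauchy} with $K=0$, we see that $\Phi_L(0)$ is $H_L[W_{2/3}\,\varphi]$ times a factor that does not depend on $\vartheta$. Hence
\begin{equation}
\label{Q}
\EE_L\big((2\cos\vartheta)^N\big)=Q_L(2/3)\;\EE_L\left(2^N\right).
\end{equation}
We first evaluate $Q_L(\beta)$ for $\beta=\vartheta/\pi$, and then we show that $\beta$ affects only the constant.

\medskip

Let $p_n$ be the orthonormal polynomials for $W_\beta$. They are the continuous Hahn polynomials with parameters $\frac{1-\beta}2,\frac{1+\beta}2,\frac{1-\beta}2,\frac{1+\beta}2$; see \cite{cp} for their role in the enumeration of alternating sign matrices. By \cite[Section~9.4]{kls}, the total mass of $W_\beta$ is $2\beta/\sin\pi\beta$, and
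\begin{equation}
\label{three}
xp_n=a_{n+1}p_{n+1}+a_np_{n-1},\qquad a_n=\frac{c_n}{2\sqrt{4n^2-1}},\qquad c_n=n\sqrt{n^2-\beta^2}.
\end{equation}
Thus $H_L[W_\beta]=\prod_{n<L}h_n(\beta)$ with $h_n(\beta)=a_1^2\cdots a_n^2\cdot2\beta/\sin\pi\beta$. The product formula for the sine gives
$$
\frac{h_n(\beta)}{h_n(0)}=\prod_{j>n}\Big(1-\frac{\beta^2}{j^2}\Big)^{-1}=1+\frac{\beta^2}{n}+O(n^{-2}),
$$
so that $H_L[W_\beta]\sim C\,L^{\beta^2}H_L[W_0]$.

For $\beta=\vartheta/\pi$ we have $W_\beta(x)\varphi(x)=W_{\beta/2}(x-\ii\beta/4)$. The function $W_{\beta/2}$ has no poles in $|\operatorname{Im}x|\le\beta/4$, and a translation of the variable does not change a Hankel determinant. Therefore
\begin{equation}
\label{solvable}
Q_L(\vartheta/\pi)=\frac{H_L[W_{\beta/2}]}{H_L[W_\beta]}\sim C\,L^{-3\vartheta^2/(4\pi^2)}.
\end{equation}

\subsection{Changing $\beta$ -- a trace class perturbation}
Let $M^\beta$ be the matrix with the entries $\int p_np_m\tanh(\pi x)\,W_\beta\,dx$, $n,m\ge0$. The polynomials are dense in $L^2(W_\beta)$, so $M^\beta$ is unitarily equivalent to multiplication by $\tanh\pi x$. In particular, it is self-adjoint on $\ell^2$ and has essential norm $1$.

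\begin{lem}
\label{trace}
For $0\le\beta<1$, the operator $M^\beta-M^0$ is of trace class.
\end{lem}

{\it Proof.} Let $\delta f(x)=f(x+\frac\ii2)-f(x-\frac\ii2)$ and $\mathcal{D}f=-\delta\big((x^2+\beta^2/4)\,\delta f\big)$. Then $\mathcal{D}x^n=n(n+1)x^n+\text{lower terms}$. For polynomials $f$ and $g$ we have
$$
g\,\mathcal{D}f-f\,\mathcal{D}g=-\delta\big((x^2+\beta^2/4)\,U\big),\qquad U(x)=f(x+\tfrac\ii2)g(x-\tfrac\ii2)-f(x-\tfrac\ii2)g(x+\tfrac\ii2).
$$
The function $\widetilde W(x)=(x^2+\beta^2/4)\,W_\beta(x\pm\frac\ii2)$ is holomorphic in the strip $|\operatorname{Im}x|\le1/2$. Its value at $0$ is $-\kappa^2/4$, where $\kappa=\beta/\sin(\pi\beta/2)$, and $\kappa=2/\pi$ for $\beta=0$. Integrating around the boundary of the strip, we find
\begin{align*}
\int_{\mathbb{R}}(g\,\mathcal{D}f-f\,\mathcal{D}g)\,W_\beta\,dx&=\oint U\widetilde W\,dx=0,\\
\int_{\mathbb{R}}(g\,\mathcal{D}f-f\,\mathcal{D}g)\tanh(\pi x)\,W_\beta\,dx&=\oint U\widetilde W\coth(\pi x)\,dx=-\frac{\ii\kappa^2}{2}\,U(0).
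\end{align*}
The first identity shows that $\mathcal{D}p_n=n(n+1)p_n$. Define real numbers $r_n$ by $\kappa\,p_n(\ii/2)=\ii^n\sqrt{(4n+2)/\pi}\;r_n$. As $p_n$ has the parity of $n$, the diagonal of $M^\beta$ is zero, and the second identity gives
\begin{equation}
\label{entries}
M^\beta_{n,m}=r_nr_m\,\frac{2\sqrt{(2n+1)(2m+1)}\,\sin\frac{\pi(n-m)}2}{\pi(n-m)(n+m+1)}\qquad(n\ne m).
\end{equation}

By \eqref{three}, $(2n+1)r_n=c_{n+1}r_{n+1}-c_nr_{n-1}$. For $\beta=0$ this yields $r_n=1$ for all $n$. In general, put $t_n=c_n(r_n-r_{n-1})$. Since $c_n=n^2-\beta^2/2+O(n^{-2})$, we have
$$
t_{n+1}+t_n=(2n+1-c_{n+1}+c_n)\,r_n=O(n^{-2})\,r_n,\qquad r_{n+1}=r_n+t_{n+1}/c_{n+1}.
$$
So $|r_n|+|t_n|$ grows by a factor of at most $1+O(n^{-2})$ in each step, and it is bounded. Consequently $(-1)^nt_n=t+O(n^{-1})$ for some $t$. This gives $r_n-r_{n-1}=(-1)^nt\,n^{-2}+O(n^{-3})$, and hence $r_n=r+O(n^{-2})$ for some $r$.

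By \eqref{entries}, $M^\beta=\operatorname{diag}(r_n)\,M^0\operatorname{diag}(r_n)$. As $\sum_n|r_n-r|<\infty$, the operator $M^\beta-r^2M^0$ is of trace class. Comparing essential norms gives $r^2=1$. \qed

\medskip

Let $M^\beta_L$ be obtained from $M^\beta$ by keeping the first $L$ rows and columns and setting all other entries to zero. Put
$$
E^\beta_L=1+\ii\tan(\vartheta/2)\,M^\beta_L,\qquad E^\beta=1+\ii\tan(\vartheta/2)\,M^\beta.
$$
Since $\varphi=\cos(\vartheta/2)+\ii\sin(\vartheta/2)\tanh\pi x$, we have $Q_L(\beta)=\cos^L(\vartheta/2)\det E_L^\beta$. This is positive, because the spectrum of $M_L^\beta$ is symmetric by parity. The inverses of the $E^\beta_L$ have norm at most $1$, and they converge strongly to the inverse of $E^\beta$. By Lemma~\ref{trace}, $E^{2/3}_L-E^\beta_L$ converges in trace norm. Therefore
$$
\frac{Q_L(2/3)}{Q_L(\beta)}=\det\Big(1+(E^\beta_L)^{-1}(E^{2/3}_L-E^\beta_L)\Big)\longrightarrow\det\big((E^\beta)^{-1}E^{2/3}\big).
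$$
The limit is the Fredholm determinant of an invertible operator, so it is not zero. Taking $\beta=\vartheta/\pi$ and using \eqref{Q} and \eqref{solvable} completes the proof of Proposition~\ref{asy}. \qed

\section{Proof of Theorem~\ref{main}}
\label{plane}

Let $n$ be large and $L=4n$. The box $\Lambda_{n+2}$ embeds in the cylinder, so events inside it have the same probability as in the plane. By Proposition~\ref{asy}, it suffices to show that
\begin{equation}
\label{compare}
\PP_L(N=0)\asymp\pi_1(n)\qquad\text{and}\qquad\PP_L(\mathcal{A}_k)\asymp\pi_{2k}(n).
\end{equation}
We use two standard results on critical bond percolation on the square lattice.

\begin{enumerate}
\item {\it The Russo--Seymour--Welsh estimate.} A rectangle of given shape is crossed in the long direction by an open path with a probability that is bounded below uniformly in its size. The same holds for dual-open paths. By the Harris inequality, crossings of a bounded number of rectangles can be combined.
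\item {\it Kesten's separation of arms.} Fix $2k$ disjoint intervals $J_1,\ldots,J_{2k}$ in cyclic order on $\partial\Lambda_1$. At the cost of a constant factor in $\pi_{2k}(n)$, one may require that the $j$-th arm runs from $rJ_j$ to $nJ_j$ and that the arms are well separated at their ends. At the cost of a further constant factor, such arms can be continued outside $\Lambda_n$ through prescribed disjoint corridors, each made of a bounded number of rectangles with sides of order $n$. See \cite{kesten} and \cite[Section~4]{nolin}, and see \cite[Section~6]{dmt} for any number of arms on the square lattice.
\end{enumerate}

\subsection{One arm}
We have $N=0$ if and only if the cluster of the origin contains a non-contractible cycle. Indeed, if there is no such cycle, then the outer boundary of this finite cluster is a contractible loop around the origin. Conversely, a contractible loop around the origin confines the cluster to a disc. In particular, $\PP_L(N=0)\le\pi_1(n)$.

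For the lower bound, consider an open path from the origin to $\partial\Lambda_n$, an open circuit around the origin in $\Lambda_n\setminus\Lambda_{n/2}$, and a non-contractible open cycle in the band $|y|\le n/4$. The circuit meets both the path and the cycle, so together they force $N=0$. By (1) and the Harris inequality, all three exist with probability at least a constant times $\pi_1(n)$.

\subsection{An even number of arms}
The $2k$ ends of the strands divide a neighbourhood of the slit into $2k$ sectors. Each sector contains a lattice point of the slit, where the interior points are counted once on each side. The parities of these points alternate in cyclic order.

If $\mathcal{A}_k$ occurs, then no strand stays inside $\Lambda_{n+2}$. So there are $2k$ disjoint pieces of loops from the slit to $\partial\Lambda_{n+2}$. Between any two consecutive pieces there is an open or a dual-open path from the corresponding sector to $\partial\Lambda_n$, and the types alternate. Hence $\PP_L(\mathcal{A}_k)\le\pi_{2k}(n)$.

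For the lower bound we apply (2). We take $J_1$ near the top of the box, $J_2,\ldots,J_k$ on its right, $J_{k+1}$ near the bottom, and $J_{k+2},\ldots,J_{2k}$ on its left. For $2\le j\le k$, the arms $j$ and $2k+2-j$ have the same type, and we join them through a corridor around the back of the cylinder. We continue arm $1$ upwards and join it to a non-contractible cycle of its own type in the band $2n\le y\le3n$. We do the same with arm $k+1$ in the band $-3n\le y\le-2n$. These corridors can be chosen disjoint. Finally, we prescribe the boundedly many squares in $\Lambda_r$ so that the arms are joined to the $2k$ sectors by disjoint paths of the appropriate types that do not return to the slit. This is possible because $r$ is large. The resulting event has probability at least a constant times $\pi_{2k}(n)$.

This event implies $\mathcal{A}_k$. To see this, shrink the slit to a point, and suppose that some strand is contractible. It bounds a closed disc that contains one of the sectors. Open and dual-open paths do not cross loops, so the disc contains the arm of this sector together with its continuation. But these contain a non-contractible closed curve, which is a contradiction. This proves \eqref{compare} and Theorem~\ref{main}. \qed

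\subsection{The scaling relations}
Kesten \cite{kesten} proved that, near $p=1/2$,
$$
|p-\tfrac12|\,\xi(p)^2\,\pi_4(\xi(p))\asymp1,\qquad \chi(p)\asymp\xi(p)^2\,\pi_1(\xi(p))^2,
$$
and that $\theta(p)\asymp\pi_1(\xi(p))$ for $p>1/2$; see also \cite[Section~7]{nolin}. At $p=1/2$ one has $\PP(v\in C)\asymp\pi_1(|v|)^2$ and $\PP(|C|\ge n^2\pi_1(n))\asymp\pi_1(n)$, see \cite{kesten,bcks}. Inserting $\pi_1(n)\asymp n^{-5/48}$ and $\pi_4(n)\asymp n^{-5/4}$ gives Corollary~\ref{exponents}. \qed

\subsection{A final remark}
The two exact formulas are linked. The values of $N$ at the two endpoints of a unit segment of the grid differ by $1$ if the loop through its midpoint is contractible. Otherwise both values are $0$. Hence $\EE_L((-1)^N)=\PP_L(\mathcal{A}_1)$, and the determinant in Theorem~\ref{nest} equals $A_L$ for $w=-1$. This agrees with the evaluations in \cite{cekz}.

\medskip

Our proofs do not use the Razumov--Stroganov correspondence, but it translates the results back into enumeration. By \cite{cs2}, $\Psi_\sigma(0)$ counts the half-turn symmetric alternating sign matrices of order $L$ whose fully packed loop configuration has link pattern $\sigma$. So Theorem~\ref{arms} says that the pairs of such matrices with $I_{k,k}(\sigma,\tau)=1$ are equinumerous with the $(L-k,2k+1)$-alternating sign trapezoids. For $k=1$, they are equinumerous with all alternating sign matrices of order $L$. We do not know a bijection even in this case.

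\end{document}
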